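# The 5-leg vertex in K-theoretic DT theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nekrasov and Okounkov predicted that the K-theoretic Donaldson–Thomas counts of a threefold $X$ inside a Calabi–Yau fivefold $Z$ are rational functions that depend only on $Z$. We prove this for all toric $Z$, including the case when $X$ has several interacting components. The proof produces a 5-valent tensor with rational entries, symmetric in the five coordinates of $\mathbb C^5$, whose expansions are the 3-leg vertices with descendents.

## 1. Introduction

### 1.1

Let $Z$ be a Calabi–Yau fivefold, and let $\mathbb C^\times_q$ be a group of automorphisms that preserves the 5-form and fixes a threefold $X\subset Z$. Nekrasov and Okounkov [NO] conjectured that the K-theoretic Donaldson–Thomas (DT) counts of $X$ compute the index of M2-branes in $Z$. The boxcounting variable becomes the coordinate on $\mathbb C^\times_q$. If $X$ is disconnected, its components interact through the curves that join them.

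A moduli space of membranes is still missing, but the conjecture has two consequences that do not refer to it. The counts should be rational in $q$, and different choices of $\mathbb C^\times_q$ in the same $Z$ should give the same function. The second prediction relates different threefolds and exchanges boxcounting with equivariant variables. We prove both predictions for all toric $Z$.

### 1.2

For toric $Z$ the question is local. Kononov, Okounkov and Osinenko [KOO] computed the vertex with two legs and found that it looks like a count of membranes. After rescaling, their formula is symmetric in the three directions transverse to the legs, although only one of these lies in $X$. They did not expect such a formula for more legs.

We show that the symmetry persists. A membrane can leave a fixed point along five axes. DT theory sees three of them as legs of a plane partition and the other two as descendent insertions. There are twenty ways to choose the latter ordered pair, and hence twenty 5-valent tensors, which are series in different variables.

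Theorem 1 says that, up to a change of basis on each leg, these are expansions of a single tensor with rational entries, and that the same holds for edges. Theorem 2 deduces the duality. It also assigns a partition function to toric fivefolds that have no $\mathbb C^\times_q$ at all.

### 1.3

Earlier results concern special geometries or limits. Rationality with one leg and descendents is due to Smirnov [Sm]. Arbesfeld [Ar] derived dualities in the refined limit. The 2-leg formula gives the counts for strip geometries [KOO, HS]. Fasola and Monavari [FM] computed the degree zero theory of interacting copies of $\mathbb C^3$.

On the Gromov–Witten side, Schuler [Sc] found a vertex formalism for restricted torus actions, and [GPS] studies reduced curves with up to five branches. Numerical evidence for general torus actions is collected in [HS].

### 1.4

We slice an ideal by planes, which writes the vertex as a limit of rank $N$ Nekrasov functions with adjoint matter. These functions have a symmetry that exchanges two coordinates of $\mathbb C^5$. The other legs appear in the expansion at large $N$. This compares any two choices of $\mathbb C^\times_q$ that share a coordinate. The comparisons patch together, and rationality follows.

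The symmetry of the Nekrasov function is known in physics [HIKLV, BHIR], and is closely related to the duality proved in [FOS]. We derive it from the blow-up formula of [KLTa], using blow-up equations as a recursion in the manner of [NY]. The link between the vertex and this Nekrasov function is related to the spiralling branes of [Ze]. It also appears in [BM], where related large $N$ expansions of the M5-brane index are conjectured.

### 1.5

We do not construct a moduli space of membranes, and we do not give a closed formula for the vertex. We work with Hilbert schemes of curves, whereas [NO] prefer stable pairs. The two versions agree by [KLTh] when the components of $X$ do not interact. In the interacting case our theorem concerns the Hilbert scheme version.

## 2. The setup and the result

### 2.1 The basic geometry

**2.1.1.** Let $Z$ be a smooth quasiprojective toric fivefold with trivial canonical bundle. Let $\mathsf T$ be the 4-dimensional torus preserving the 5-form. At a fixed point $o$ we have coordinates $x_1,\dots,x_5$ of weights $t_1,\dots,t_5$, with $\prod t_i=1$. Characters are those of spaces of sections, so the tangent weights are $t_i^{-1}$.

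An *edge* is a compact invariant curve. If it closes the $x_i$-axis and has normal degrees $\sigma_j$, the weights at its other end are $t_i^{-1}$ and $t_jt_i^{-\sigma_j}$.

Let $\mathbb K$ be the field of rational functions in the $t_i^{1/2}$, where $\prod t_i^{1/2}=1$. A bar inverts all weights. We put $\{w\}=\hat{\mathsf a}(w)=w^{1/2}-w^{-1/2}$ and extend $\hat{\mathsf a}$ multiplicatively. We write $\mathsf S^\bullet$ for the plethystic exponential, so that $\mathsf S^\bullet w=1/(1-w)$ and
$$
\hat{\mathsf a}(V)=(-1)^{\operatorname{rk}V}(\det V)^{-1/2}\,\mathsf S^\bullet(-V).
$$

**2.1.2.** A subgroup $\mathbb C^\times_q\subset\mathsf T$ is *admissible* if its weights at every fixed point are $(0,0,0,1,-1)$ in some order. Its *frame* at $o$ is the ordered pair $F=(a,b)$ such that $t_a\to0$ and $t_b\to\infty$ as $q\to0$. Let $\mathbb K_F$ be the corresponding completion of $\mathbb K$. We write formulas in the frame $(4,5)$ and put
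$$
q=(t_4/t_5)^{1/2},\qquad \kappa=(t_1t_2t_3)^{1/2},\qquad c=\frac{1-\kappa^2}{\prod_{i\le3}(1-t_i)} .
$$

The fixed locus $X$ has normal bundle $L_4\oplus L_5$, with fibers $t_4^{-1}$ and $t_5^{-1}$. An edge not contained in $X$ is called *connecting*. A connecting edge along $x_4$ has either $\sigma_5=-2$, or $\sigma_5=\sigma_j=-1$ for one $j\le 3$. Its other normal degrees vanish.

### 2.2 DT counts

We take as definitions the fixed-point form of the integrands in [NO, Section 3]. Let $I\subset\mathcal O_X$ be the ideal of a compact invariant subscheme $Y$ of dimension at most 1. Its weight is
$$
\mathsf w(I)=(-1)^{\operatorname{rk}\chi(\mathcal O_Y\otimes L_5)}\,\det\chi\big(\mathcal O_Y\otimes(L_5-L_4)\big)^{1/2}\;\hat{\mathsf a}\big(\chi(I,I)-\chi(\mathcal O,\mathcal O)\big).\tag{1}
$$
For $Z=X\times\mathbb C^2$ the factor in front of $\hat{\mathsf a}$ is $(-q)^{\chi(\mathcal O_Y)}$.

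Introduce a variable $Q_e$ for every edge. Let $\mathsf I_o$ be the character of the derived fiber of $I$ at $o$. The interaction term is
$$
\Phi(I)=\mathsf S^\bullet\Big(\sum_C Q^C\,\hat{\mathsf a}(-\chi(N_C))\;\bar{\mathsf I}_o\,\mathsf I_{o'}\Big).
$$
Here $C$ runs over reduced chains of connecting edges, and $N_C$ is the normal bundle. The chain leaves $o$ along the first direction of the frame and arrives at $o'$ along the second. We define $\mathsf Z^q$ to be $\sum_IQ^{[Y]}\mathsf w(I)\Phi(I)$, divided by its value at $Q=0$.

### 2.3 Vertices and edges

**2.3.1.** Let $I\subset\mathbb C[x_1,x_2,x_3]$ be a monomial ideal with legs $\lambda_1,\lambda_2,\lambda_3$ and normalized volume $|I|$. Put
$$
u(I)=\frac{\bar{\mathsf I}\,\mathsf I-1}{\prod_{i\le3}(1-t_i)},\qquad U(I)=u(I)-\sum_{i=1}^3u(\text{cylinder on }\lambda_i),\qquad \mathsf w_o(I)=(-q)^{|I|}\,\hat{\mathsf a}(U(I)).
$$
By [MNOP], the weight (1) is a product of these vertex weights and of nonzero edge weights $\mathsf w_e(\lambda)$.

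For $i\le3$, let $\mathcal F^F_i$ be the graded space with a basis of partitions. Let $\mathcal F_4^F$ and $\mathcal F_5^F$ be the symmetric functions in alphabets $\mathbf p$ and $\mathbf r$. The *vertex in the frame $F$* is
$$
\mathsf V^F=\frac1{V_0}\sum_I\mathsf w_o(I)\;\lambda_1\otimes\lambda_2\otimes\lambda_3\otimes\mathsf S^\bullet\big(\mathbf p\,\bar{\mathsf I}+\mathbf r\,\mathsf I-\mathbf p\,\mathbf r/c\big),\tag{2}
$$
where $V_0$ makes the degree zero component equal to 1. Its entries lie in $\mathbb K_F$. For a set $\Sigma$ of legs, $\mathsf V^F_\Sigma$ denotes the part of degree zero on all other legs.

**2.3.2.** Each edge gives a pairing $\mathsf E^F$ between the spaces at its two ends. For an edge in $X$ it is diagonal, with entries $\mathsf w_e(\lambda)$. For a connecting edge it is determined by
$$
\mathsf E^F\big(\mathsf S^\bullet(\mathbf pA),\mathsf S^\bullet(\mathbf rB)\big)=\mathsf S^\bullet\big(\hat{\mathsf a}(-\chi(N_e))AB\big).
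$$

A node of $C$ with branches along $x_i$ and $x_j$ contributes to $\hat{\mathsf a}(-\chi(N_C))$ the factor
$$
\{t_it_j\}^{-1}\prod_{l\ne i,j}\{t_l\}.\tag{3}
$$
For $\{i,j\}=\{4,5\}$ this equals $-1/c$. Hence $\mathsf Z^q$ is the contraction of the tensors $\mathsf V^F$ by the pairings $\mathsf E^F$, with degree $d$ on an edge $e$ weighted by $Q_e^d$.

These definitions are compatible with relabeling the coordinates. They are also invariant under inverting all weights and reversing the frame. We refer to this as *inversion*.

### 2.4 Main result

A *gauge transformation* is a collection of degree-preserving linear isomorphisms, one for each leg, equal to 1 in degree zero.

**Theorem 1.** *There exist graded vector spaces $\mathcal F_1,\dots,\mathcal F_5$, a tensor $\mathsf V$ in their completed tensor product, and a pairing $\mathsf E$ for every direction and every choice of normal degrees, all defined over $\mathbb K$, with the following properties.*

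1. *For each of the twenty frames $F$, a unique gauge transformation over $\mathbb K_F$ takes $\mathsf V^F$ to $\mathsf V$.*
2. *These transformations take every pairing $\mathsf E^F$, for edges in $X$ and for connecting edges, to $\mathsf E$.*

In particular, $\mathsf V$ is invariant under all permutations of the five coordinates, up to a unique gauge transformation.

## 3. Proof of Theorem 1

We write
$$
y=t_3,\quad h=t_4,\quad \hbar=t_1t_2,\quad z=t_5^{-1}=\hbar yh,\quad M=(1-t_1)(1-t_2),\quad \Bbbk=\mathbb Q(t_1^{1/2},t_2^{1/2}).
$$
Thus $c=(1-\hbar y)/M(1-y)$.

### 3.1 A symmetry of the Nekrasov function

**3.1.1.** For a partition $\pi$, let $I_\pi\subset\mathbb C[x_1,x_2]$ be its ideal and $\Delta_\pi=1-M\sum_{(i,j)\in\pi}t_1^it_2^j$ the character of its derived fiber. Put
$$
T_{\pi\pi'}=(1-\bar\Delta_\pi\Delta_{\pi'})/M .
$$
This is the character of a representation of dimension $|\pi|+|\pi'|$ [CO], and $\bar T_{\pi\pi'}=\hbar T_{\pi'\pi}$. The tangent space $T_\pi=T_{\pi\pi}$ to the Hilbert scheme contains no power of $\hbar$.

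**Lemma 3.1.** *Let $w'\mid w$ be monomials in $x_1,x_2$, identified with their weights. Then $\mathsf S^\bullet(-\frac{w'}wT_{\pi\pi'})\neq0$ if and only if $wI_\pi\subset w'I_{\pi'}$. If $\pi\ne\pi'$, then $\mathsf S^\bullet(-T_{\pi\pi'})$ vanishes at $\hbar=1$.*

*Proof.* The trivial weight occurs in $\frac{w'}wT_{\pi\pi'}$ with multiplicity $1-\chi(wI_\pi,w'I_{\pi'})^{\mathsf T}$. If the inclusion fails, there is no invariant homomorphism. Since $\operatorname{Ext}^2=0$, the multiplicity is then positive.

If the inclusion holds, all generators and relations of $wI_\pi$ have degrees in $w'I_{\pi'}$. The invariant Euler characteristic is then 1.

Finally, if $\pi\ne\pi'$, one of the two inclusions between $I_\pi$ and $I_{\pi'}$ fails. So $T_{\pi\pi'}$ contains $1$ or $\hbar^{-1}$. ∎

**3.1.2.** For a Laurent polynomial $\mathsf I=\sum y^n\delta_n$ put
$$
\mathcal B(\mathsf I)=-c\sum_{m,n}y^{\max(n-m,0)}\,\bar\delta_m\delta_n=-(1-\hbar y)\Big[\frac{\bar{\mathsf I}\,\mathsf I}{M(1-y)}\Big]_{\ge0},
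$$
where the bracket keeps the nonnegative powers in the expansion at $y=0$. If no exponent of $y$ in $\mathsf J$ exceeds an exponent in $\mathsf I$, then
$$
\mathcal B(\mathsf J+\mathsf I)=\mathcal B(\mathsf J)+\mathcal B(\mathsf I)-c\,\bar{\mathsf J}\,\mathsf I-c\cdot(\bar{\mathsf I}\,\mathsf J)|_{y=1}.\tag{4}
$$

A *stack* is a sequence of slices $e_n=w_n\Delta_{\pi_n}$, $0\le n<N$. We put $v_n=w_n/w_{n-1}$. The *class* of the stack is $\mathsf I^{\rm fin}=(1-y)\sum y^ne_n$. Summation by parts gives
$$
\mathcal B(\mathsf I^{\rm fin})=\frac{1-\hbar y}M\Big((1-y)\sum_{m<n}y^{n-m-1}\bar e_me_n-\sum_n\bar e_ne_n\Big).\tag{5}
$$
Define
$$
\mathscr N_N(v;y,h)=\sum_{\pi_0,\dots,\pi_{N-1}}h^{\sum|\pi_n|}\;\mathsf S^\bullet\Big(\mathcal B(\mathsf I^{\rm fin})+\frac NM-\sum_{n=1}^{N-1}\frac{v_n}M\Big).
$$
The constant term in $y$ of the argument is $\sum T_{\pi_n}-\sum v_nT_{\pi_{n-1}\pi_n}$. So $\mathscr N_N\in\Bbbk[v][[y,h]]$, and its coefficients are regular at $\hbar=1$.

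**Proposition 3.2.** $\mathscr N_N(v;y,h)=\mathscr N_N(v;h,y)$.

**3.1.3.** We first derive the equations used in the proof. Put $\mathscr N^+=\mathscr N_N\cdot\mathsf S^\bullet(\sum v_n/M)$.

Consider the generating function of $\chi_{-y}$-genera of the moduli spaces of framed rank $N$ sheaves on $\mathbb P^2$. We take the framing weights $a_n=y^nw_n$ and the instanton parameter $zy^{-N}$. A fixed point contributes $\mathsf S^\bullet((1-y)\bar T)$, where $T=\sum\frac{a_n}{a_m}T_{\pi_m\pi_n}$.

Let $A$ be the summand of $T$ indexed by $m<n$. By Serre duality, the summands $(m,n)$ and $(n,m)$ together contribute
$$
y^{\operatorname{rk}A}\,\mathsf S^\bullet\big((1-y^{-1})(1-\hbar y)A\big).\tag{6}
$$
A diagonal summand contributes $\hbar^{-|\pi|}\mathsf S^\bullet((1-\hbar y)T_\pi)$. Comparing with (5), we see that $\mathscr N^+$ is this generating function multiplied by
$$
\mathsf S^\bullet\Big(\frac{N\hbar y}M-\frac{(1-y^{-1})(1-\hbar y)}M\sum_{m<n}\frac{a_n}{a_m}\Big).
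$$
For $N=1$, the known formula for the Hilbert scheme [RW] gives the symmetric expression
$$
\mathscr N_1=\mathsf S^\bullet\Big(\frac{\hbar\,(y+h-yh(t_1+t_2))}{M(1-z)}\Big).\tag{7}
$$

Now blow up the origin, with exceptional curve $E$. Fixed points carry additional line bundles $\mathcal O(-k_nE)$. We regard $\mathbf n=(k_i-k_{i-1})_{i=1}^{N-1}$ as a vector in the weight lattice of $SL_N$, written in the basis of fundamental weights $\omega_i$. Thus $\rho=(1,\dots,1)$.

Fixing the first Chern class restricts $\mathbf n$ to a coset $P$ of the root lattice. The main theorem of [KLTa] states that the generating function on the blow-up is the one on the plane times
$$
\prod_{m>0}(1-z^m)^{-N}\sum_{\mathbf n\in P}z^{(\mathbf n,\mathbf n)/2}y^{(\rho,\mathbf n)} .
$$
On the blow-up, the rank of $A$ in (6) increases by $\binom{k_n-k_m+1}2$. So the theorem reads
$$
\sum_{\mathbf n\in P}z^{(\mathbf n,\mathbf n)/2}y^{(\rho,\mathbf n)}\Big(\prod_{j=1,2}\mathscr N^+_{(j)}(v_it_j^{n_i};\,y,\,ht_j)-\frac{\mathscr N^+(v;y,h)}{\prod_{m>0}(1-z^m)^N}\Big)=0.\tag{8}
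$$
The subscripts $(1)$ and $(2)$ replace $(t_1,t_2)$ by $(t_1,t_2/t_1)$ and $(t_1/t_2,t_2)$.

The generating function on the plane is unchanged, fixed point by fixed point, under $y\mapsto1/\hbar y$ with $z$ and $a_n$ fixed. Apply the blow-up theorem with $1/\hbar y$ in place of $y$. Then undo this substitution in each chart, where $\hbar$ has become $\hbar/t_j$. The arguments in the $j$-th chart are now $(v_it_j^{n_i-1};\,yt_j,\,h)$.

After the shift $\mathbf n\mapsto\mathbf n+\rho$, the weight $z^{(\mathbf n,\mathbf n)/2}(\hbar y)^{-(\rho,\mathbf n)}$ becomes a constant multiple of $z^{(\mathbf n,\mathbf n)/2}h^{(\rho,\mathbf n)}$. In both versions the term $N\hbar y/M$ is the sum of its values in the two charts, because blowing up preserves $\chi(\mathcal O)$ and $\chi(K)$. Therefore $\mathscr N^+(v;h,y)$ also satisfies (8).

**3.1.4.** *Proof of Proposition 3.2.* Take the least $N$ for which the claim fails. By (7), $N>1$. Order monomials first by the exponent of $h$ and then by that of $y$. Write
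$$
\mathscr N_N(v;h,y)/\mathscr N_N(v;y,h)=1+\delta\,y^Ah^B+\text{higher terms},\qquad 0\ne\delta=\sum_C\delta_Cv^C .
$$
Setting $v_i=0$ cuts the stack in two. So, by minimality of $N$, only exponents with all $C_i\geq1$ occur.

In each coset $P$, the weight in (8) has a unique lowest term, at $\mathbf n=0$ or at $\mathbf n=-\omega_i$. Comparing the lowest terms of (8) for our two solutions gives
$$
t_1^e\,\delta_C(t_1,t_2/t_1)+t_2^e\,\delta_C(t_1/t_2,t_2)=\delta_C(t_1,t_2),\qquad e\in\{B,\,B-C_1,\dots,B-C_{N-1}\}.
$$
Three distinct values of $e$ force $\delta_C=0$. So we may assume that all $C_i$ equal some $m$. Eliminating one term from the two remaining equations shows that $\hbar^{-B}(1-t_1^m)(1-t_2^m)\delta_C$ is invariant under $t_2\mapsto t_2/t_1$. By symmetry it is also invariant under $t_1\mapsto t_1/t_2$, so it is a constant $\gamma_m$.

Now set $\hbar=1$ and all $v_i=1$. By Lemma 3.1 only stacks with equal partitions contribute, and for these $\mathsf I^{\rm fin}=(1-y^N)\Delta_\pi$. Hence $\mathscr N_N$ becomes $\mathscr N_1(y^N,h^N)$, which is symmetric. It follows that
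$$
\sum_m\frac{\gamma_m}{(1-t_1^m)(1-t_1^{-m})}=0 .
$$
Looking at poles at primitive roots of unity, we find that all $\gamma_m$ vanish. This is a contradiction. ∎

### 3.2 Slices of the vertex

A monomial ideal is an infinite stack
$$
I=\bigoplus_{n\ge0}x_3^n\,w_nI_{\pi_n},\qquad \mathsf I=(1-y)\sum_{n\geq 0} y^ne_n .
$$
The exponents of $x_2$ and $x_1$ in the monomials $w_n$ are the parts of $\lambda_1$ and $\lambda_2$. For large $n$ we have $\pi_n=\lambda_3$. Put $r=\sum(|\pi_n|-|\lambda_3|)$ and
$$
W(I)=h^r\,\mathsf S^\bullet\Big(\mathcal B(\mathsf I)+c+\sum_{n\ge1}\frac{1-v_n}M\Big)\in h^r\,\Bbbk[[y]].
$$
By Lemma 3.1, the same expression vanishes for stacks that do not form an ideal.

**Lemma 3.3.** *We have*
$$
\mathsf w_o(I)=b(\lambda_1,\lambda_2)\,b'(\lambda_3)\,W(I),
$$
*where $b$ and $b'$ are powers of $h$ times nonzero elements of $\Bbbk((y^{1/2}))$, and $b'(\varnothing)=1$. For any chain of edges in the toric surface spanned by the directions 1 and 2, with any partitions on them, $\prod_ob\,\prod_e\mathsf w_e$ is the same in the frames $(4,5)$ and $(3,5)$.*

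*Proof.* We have $\bar U=-\hbar yU$. This duality exchanges the negative and nonnegative powers of $y$, so
$$
\hat{\mathsf a}(U)=(-\kappa)^{\operatorname{rk}U_{\ge0}}\,\mathsf S^\bullet\big(-(1-\hbar y)U_{\ge0}\big).\tag{9}
$$
The second factor agrees with the one in $W(I)$ up to factors depending only on $(\lambda_1,\lambda_2)$ or only on $\lambda_3$.

Let $I^\circ$ be the ideal with the same $w_n$ and all $\pi_n$ empty, and write $\lambda=\lambda_3$. By (4) and (5), for large $N$,
$$
U_{\ge0}-U^\circ_{\ge0}=-\sum_{n<N}T_{\pi_n}+(1-y)\sum_{m<n<N}y^{n-m-1}\frac{w_n}{w_m}T_{\pi_m\pi_n}+\frac{y^N(\bar{\mathsf I}\Delta_\lambda-\bar{\mathsf I}^\circ)+MT_\lambda}{M(1-y)} .
$$
Substitute $\mathsf I=\mathsf I^\circ+\Delta_\lambda-1-M(1-y)\beta$, where $\beta$ is a Laurent polynomial of rank $r$. The three terms then have ranks $-2r-2N|\lambda|$, $0$ and $r+2N|\lambda|$, with sum $-r$. Since $|I|=r+|I^\circ|$ and $q=h\kappa$, the first claim follows.

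For the second claim, let $\mathcal L,\mathcal H,K$ be the line bundles on the surface with fibers $y,h,\hbar$. Let $\ell,\eta,k$ be their equivariant first Chern classes. The partitions on the edges define compact divisors $D_0\ge D_1\ge\cdots$ with $w_n=\mathcal O(-D_n)$. Put
$$
\mathcal U=-(1-\mathcal L)\sum_{m<n}\mathcal L^{n-m-1}(\bar w_mw_n-1),\qquad\mathcal G=\sum_n\mathcal L^n(1-w_n).
$$
The first sum telescopes to a finite one. The product in question is the weight (1) of the curve with these slices, divided by $\prod_oW$.

The argument for (9), applied globally, gives $\chi(I,I)-\chi(\mathcal O,\mathcal O)=\chi(\mathcal U)-\overline{\chi(K\mathcal L\,\mathcal U)}$. So this quotient is $\mathsf S^\bullet\big(\sum_n\chi(\bar w_{n-1}w_n-1)\big)$, which involves neither $y$ nor $h$, times the monomial
$$
(-1)^{\operatorname{rk}\chi(\mathcal U+K\mathcal{LH}\,\mathcal G)}\,\det\chi\big((K\mathcal L-1)\,\mathcal U+(K\mathcal{LH}-\mathcal H^{-1})\,\mathcal G\big)^{1/2}.
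$$
Modulo terms of degree 3 we have
$$
\operatorname{ch}\mathcal U=-\sum_n\big(D_n+n\ell D_n+\tfrac12D_n^2\big),\qquad\operatorname{ch}\mathcal G=\sum_n\big(D_n+n\ell D_n-\tfrac12D_n^2\big).
$$
By Riemann–Roch, the exponent of the sign and the logarithm of the square root are
$$
\sum_n\int\big((k+\ell+\eta)D_n-D_n^2\big),\qquad\sum_n\int\Big((n+\tfrac12)\,\ell\eta D_n-\tfrac12(k+\ell+\eta)D_n^2\Big).
$$
Both are symmetric in $\ell$ and $\eta$. ∎

### 3.3 Adjacent frames

**3.3.1.** Consider the plane of real valuations $\nu$ on monomials in $y$ and $h$. The six frames contained in $\{3,4,5\}$ are six rays in this plane, and they cut it into six open chambers.

For an open cone $\mathfrak C$, let $\mathcal O(\mathfrak C)$ be the ring of Laurent series in $y^{1/2},h^{1/2}$ over $\Bbbk$ whose terms tend to zero for every $\nu\in\mathfrak C$. This is a domain. Let $\mathcal M(\mathfrak C)$ be its fraction field.

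The chamber between the frames $(4,5)$ and $(3,5)$ is $\mathfrak C_0=\{\nu(y)>0,\ \nu(h)>0\}$. Take $f\in\mathbb K_{(4,5)}$ and expand its coefficients at $y=0$. We say that $f$ *continues* to $\mathfrak C_0$ if this expansion converges in a subcone adjacent to the ray of $(4,5)$, and agrees there with an element of $\mathcal M(\mathfrak C_0)$. Such elements form a field, which embeds in $\mathcal M(\mathfrak C_0)$.

**Proposition 3.4.** *All entries of $\mathsf V^{(4,5)}$ and $\mathsf V^{(3,5)}$ continue to $\mathfrak C_0$. Over $\mathcal M(\mathfrak C_0)$,*
$$
\mathsf V^{(3,5)}=(G_1\otimes G_2\otimes G_{34}\otimes G_5)\,\mathsf V^{(4,5)} .
$$
*Here $G_1,G_2,G_5$ are gauge transformations, and $G_{34}$ is an isomorphism on the tensor product of legs 3 and 4 that preserves the bidegree and equals 1 in bidegree zero. The maps $G_1$ and $G_2$ identify the edge pairings of the two frames in directions 1 and 2.*

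By relabeling and inversion, the same statement holds in every chamber of every triple of coordinates. The proof occupies the rest of Section 3.3.

**3.3.2.** A *probe* is a finite stack whose ratios $v_n$ are formal variables. It is attached to the left or right end of another stack through one more formal ratio. We sum over the partitions in the probe, with their weight in $\mathscr N$, and take the coefficient of a monomial in the formal variables. We drop the factors $\mathsf S^\bullet(-v_n/M)$ for formal $v_n$, which does not affect Proposition 3.2. We denote this operation by $\langle\,\cdot\,\rangle$.

A left probe, in positions $n<0$ and with class $\mathsf J$, gives a linear functional $g\mapsto\langle g[-c\bar{\mathsf J}]\rangle$ on symmetric functions of some degree. These functionals span the dual space. Indeed, at $h=0$ the argument is $(1-\hbar y)/M$ times a sum of arbitrarily many independent variables. For the same reason, the symmetric functions $g[\xi]=\langle\mathsf S^\bullet(c\,\xi\mathsf J')\rangle$ obtained from right probes, of class $\mathsf J'$, span all symmetric functions.

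Fix $\lambda_1,\lambda_2$ and two probes. Between the probes put $N$ slices, with the $w_n$ given by $\lambda_1,\lambda_2$. Here $N\ge N_0$, where $N_0$ exceeds the lengths of both partitions. Let $Z_N$ be the resulting value of $\mathscr N$. It is symmetric in $y$ and $h$.

Let $\pi=\pi_{N-1}$, and let $I$ be the ideal obtained by repeating the last of the $N$ slices. Put $\zeta=-y^N(\bar{\mathsf I}+\bar{\mathsf J})$, which is divisible by $y$. By (4),
$$
Z_N=\sum\Big\langle h^{N|\pi|}\,W(I)\,\mathsf S^\bullet(-c\bar{\mathsf J}\mathsf I)\;\psi(\pi,\zeta)\Big\rangle,\qquad\psi(\pi,\zeta)=\mathsf S^\bullet\Big(\frac1M-c-c\,\zeta\Delta_\pi\Big)\,g[\zeta+\bar\Delta_\pi].\tag{10}
$$

**3.3.3.** Write (10) for $N=N_0$ as $\alpha(\psi)$, where $\alpha$ is a linear functional. By (4) and Lemma 3.1, adding a slice applies the operator
$$
(\mathsf Rf)(\pi,\zeta)=\sum_{\pi'\subset\pi}h^{|\pi'|}\,\mathsf S^\bullet\big(c\,(\zeta\delta-\bar\delta\Delta_{\pi'})\big)\,f\big(\pi',y(\zeta-\bar\delta)\big),\qquad\delta=\Delta_{\pi'}-\Delta_\pi .
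$$
Thus $Z_N=\alpha(\mathsf R^{N-N_0}\psi)$.

For a pair of partitions $s=(\pi,\mu)$, let $\mathbf 1_s$ be the function supported on $\pi$ and equal to the power sum $p_\mu[\zeta]$ there. We give it the bidegree $d=(|\pi|,|\mu|)$ and put $t^s=t^d=h^{|\pi|}y^{|\mu|}$. In this basis
$$
\mathsf R=(1+\mathsf R')\operatorname{diag}(t^s).
$$
The entry $\mathsf R'_{ss'}$ lies in $\Bbbk[[y]]$. It vanishes unless $\pi'\subsetneq\pi$, and it vanishes at $\hbar=1$ by Lemma 3.1. Moreover $\alpha(\mathbf 1_s)=t^s\alpha_s$, and both $\alpha_s$ and the coordinates $\psi_s$ of $\psi$ lie in $\Bbbk[[y,h]]$. Hence
$$
\sum_{N\ge N_0}x^{N-N_0+1}Z_N=\sum_{s_1,\dots,s_m}\alpha_{s_1}\mathsf R'_{s_1s_2}\cdots\mathsf R'_{s_{m-1}s_m}\psi_{s_m}\prod_{i=1}^m\frac{xt^{s_i}}{1-xt^{s_i}} .\tag{11}
$$

The size of $\pi$ strictly decreases along each path in (11), so the bidegrees on a path are distinct. Multiply (11) by $\prod_d(1-xt^d)$. In the product, every term of the coefficient of $x^n$ is divisible by $n$ distinct monomials $t^d$. The order of this coefficient in $(y,h)$ therefore grows faster than linearly in $n$. So we may substitute $x=t^{-d}$ and obtain an element of $\mathcal O(\mathfrak C_0)$.

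Only paths through bidegree $d$ survive the substitution. Dividing by $\prod_{d'\ne d}(1-t^{d'}/t^d)$, we obtain
$$
Z^{(d)}=\sum_{\deg s=d}\phi_s\,\psi^{(s)}\in\mathcal M(\mathfrak C_0).\tag{12}
$$
Here $\phi_s$ is the sum over the parts of paths that end at $s$, and $\psi^{(s)}$ is the sum over the parts that start at $s$. Every state $s'$ other than $s$ carries the factor $t^{s'}/(t^d-t^{s'})$. Both sums lie in $\mathcal M(\mathfrak C_0)$.

The function $Z^{(d)}$ depends only on the sequence $Z_N$. So it is unchanged when we exchange $y$ with $h$ and the two components of $d$.

**3.3.4.** The factors $\phi_s$ are entries of the vertex. Let $s=(\lambda_3,\mu)$. In the cone $\nu(h)>|\mu|\,\nu(y)>0$, all states preceding $s$ have $t^{s'}/t^d$ small. Expanding the geometric series gives
$$
\phi_s=\lim_{n\to\infty}t^{-(n+1)d}\alpha(\mathsf R^n\mathbf 1_s)=t^{(N_0-1)d}\sum_I W(I)\,\Big\langle\mathsf S^\bullet(\mathbf r\,\mathsf I)\;p_\mu\big[\mathbf r/c-\bar{\mathsf I}\,\big]\Big\rangle_{\mathbf r=-c\bar{\mathsf J}} .
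$$
The sum is over ideals with legs $\lambda_1,\lambda_2,\lambda_3$.

Compare this with (2), using Lemma 3.3. Up to a nonzero factor depending only on $s$ and $N_0$, it is the $(\lambda_1,\lambda_2,\lambda_3,p_\mu)$ component of $\mathsf V^{(4,5)}/b(\lambda_1,\lambda_2)$, with the left probe applied to leg 5. The dependence on $N_0$ is the monomial displayed, which is the same in both frames. Since left probes span, the entries of $\mathsf V^{(4,5)}$ continue to $\mathfrak C_0$.

**3.3.5.** As the right probe varies, the vectors $(\psi^{(s)})_{\deg s=d}$ span the whole space. They depend linearly on $g$, so we may let $g$ be an arbitrary symmetric function. All coefficients are regular at $\hbar=1$, so it suffices to check the claim there.

At $\hbar=1$ we have $\mathsf R'=0$, and hence $\psi^{(s)}=\psi_s$. By (10), these are the Taylor coefficients of $g$ at the points $\bar\Delta_\pi$, after multiplication by invertible series. These points are distinct, because a partition is determined by its contents. The jets of a polynomial at distinct points can be prescribed independently, which proves the claim.

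**3.3.6.** Choose rational linear combinations of right probes, and of left probes, that form bases in both frames. Generic combinations will do. The symmetry of (12) then gives
$$
\mathsf V^{(3,5)}=\frac{b^{(3,5)}(\lambda_1,\lambda_2)}{b^{(4,5)}(\lambda_1,\lambda_2)}\;(G_{34}\otimes G_5)\,\mathsf V^{(4,5)},
$$
with invertible $G_{34}$ and $G_5$ that are independent of $\lambda_1,\lambda_2$. We rescale them to equal 1 in degree zero.

Apply the second claim of Lemma 3.3 to chains of one and two edges. It shows that the scalar ratio is a function of $\lambda_1$ times a function of $\lambda_2$, and that these two diagonal matrices identify the edge pairings. This proves Proposition 3.4. ∎

### 3.4 Normal forms

**Lemma 3.5.**

(a) *In any frame, for $i\ne j$ and $d>0$, the degree $d$ part of $\mathcal F_i^F$ is spanned by the contractions of $\mathsf V^F_{ij}$ with covectors of degree less than $d$ on leg $j$.*

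(b) *If $i,j,l\notin F$ are distinct, each bidegree of $\mathcal F_i^F\otimes\mathcal F_j^F$ is spanned by the contractions of $\mathsf V^F_{ijl}$ with covectors on leg $l$.*

*Proof.* For legs outside $F$ it suffices to check the claims at $\kappa=1$. By [MNOP, ORV], the vertex is then
$$
\sum_\eta s_{\lambda^t/\eta}(q^{-\nu-\rho})\,s_{\mu/\eta}(q^{-\nu^t-\rho}),
$$
up to nonzero factors attached to the individual legs. Here $q^{-\nu-\rho}=(q^{-\nu_i+i-1/2})_{i\ge1}$.

For $\nu=\varnothing$ this is the matrix of a unipotent operator lowering degrees, followed by multiplication by $\mathsf S^\bullet(\mathbf p\,q^{1/2}/(1-q))$. The homogeneous components of this series generate the ring of symmetric functions, which gives (a).

We have $p_n(q^{-\nu^t-\rho})=-p_{-n}(q^{-\nu-\rho})$. The vectors $(q^{\nu_1},\dots,q^{\nu_L})$ are Zariski dense, so the power sums of the two arguments are algebraically independent functions of $\nu$. The terms with $\eta=\varnothing$ then show that the entries for different $(\lambda,\mu)$ are linearly independent functions of $\nu$. This gives (b).

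Proposition 3.4 preserves (a) for every pair of legs other than $\{3,4\}$. Applying it once extends (a) to pairs with one leg in $F$. Applying it again extends (a) to the pair $F$ itself. ∎

Lemma 3.5(a) has two consequences.

*Normal bases.* Let $\Sigma$ be a set of at least two legs, and choose $j(i)\in\Sigma\setminus\{i\}$ for each $i\in\Sigma$. Suppose bases have been chosen in degrees less than $d$. Contracting $\mathsf V^F_{i,j(i)}$ with the dual covectors gives a spanning set in degree $d$. Fix rational linear combinations of these vectors that form a basis for all twenty frames.

This defines *normal bases* by induction. The *normal form* of $\mathsf V^F_\Sigma$ is its array of entries in these bases. These entries are gauge-invariant rational expressions in the original ones. A gauge equivalence must preserve normal bases, so it is unique if it exists.

*Caps.* Attach a chain of edges to a leg, prescribe their degrees, and contract the 2-leg vertices and the pairings along the chain. We call the resulting covector a *cap*. If the pairings are nondegenerate and the chain has at least $d$ edges, then caps with strictly decreasing degrees span the covectors of degree $d$. This follows from (a) by induction on $d$.

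### 3.5 Rationality

**3.5.1.** Call an element of $\mathbb K_{(4,5)}$ *tame* if it is a ratio of two series in $h$ whose coefficients are Laurent polynomials in $y^{1/2}$ with exponents growing at most linearly. Such an element lies in $\mathcal M(\mathfrak C)$ for an open cone $\mathfrak C$ containing the ray of the frame.

**Lemma 3.6.** *The entries of the normal forms are tame. So are the entries, in the normal bases, of the pairing for any edge in direction 1.*

*Proof.* Let $X$ be a toric $\mathbb P^1$-bundle over a smooth projective toric surface $S$, with fiber coordinate $x_3$. Fix an invariant cycle $\gamma$, and a polynomial in the Adams operations of $\mathsf I_o$ and $\bar{\mathsf I}_o$ at one point. We first show that the sum of $\mathsf w(I)$ times this insertion, over ideals with cycle $\gamma$, is tame.

By Serre duality, the square roots in (1) multiply to
$$
\det\chi(\mathcal O_Y\otimes L_4)^{-1}\cdot\det\chi\big(\mathcal O_Y\otimes(1-L_4)(1-L_5)\big)^{-1/2}\det\chi(\mathcal O_Y,\mathcal O_Y)^{1/2}.
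$$
By Riemann–Roch the last two factors depend only on $\gamma$. The first is a line bundle on the Hilbert scheme. So, up to a monomial, each coefficient of our series is the localization at $\gamma$ of an integral K-theory class pushed forward from the Hilbert scheme to the Chow variety.

The Chow variety does not depend on $\chi(\mathcal O_Y)$, and its fixed points are isolated. By the localization theorem [Th], a single nonzero Laurent polynomial clears the denominators of all the coefficients.

At each fixed point of $X$, exactly one tangent weight involves $y$, and it does so to the power $\pm1$. By Lemma 3.3 and inversion, the orders of $\mathsf w_o(I)$ at $y=0$ and $y=\infty$ are bounded linearly in $r$. The same is true of $\mathsf I_o$, whose slices stabilize after $r+O(1)$ steps. So the series is tame.

Now let $X=S\times\mathbb P^1$, where $S$ is an iterated toric blow-up of $\mathbb P^1\times\mathbb P^1$. We arrange that a long chain with self-intersections $-1,-2,-2,\dots$ leaves the origin along each of the two axes. Cap legs 1 and 2 by these chains in $S\times0$. Cap leg 3 by the fiber followed by a chain in $S\times\infty$.

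The entries of $\mathsf V^F$ with respect to these caps are sums of the above form, divided by the series for $\gamma=0$. So they are tame. Caps span, so there is a gauge in which all entries are tame. The normal forms are therefore tame.

For an edge with given normal degrees, start from a Hirzebruch surface having this edge as a section. Blow up to produce the same chains along the two invariant fibers. Choose the $\mathbb P^1$-bundle and $L_4$ to have the given degrees on the edge and the previous degrees on the chains. At each end of the edge, capping leg 2 gives vectors with tame coordinates that span leg 1. Their pairings across the edge are again sums of the above form. ∎

**3.5.2.**

**Lemma 3.7.** *Suppose finitely many open cones $\mathfrak C$ cover the punctured plane, and elements $f_{\mathfrak C}\in\mathcal M(\mathfrak C)$ agree on overlaps. Then they are all equal to one rational function.*

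*Proof.* Put $x=y^{1/2}$ and $x'=h^{1/2}$. Over the complete field $\Bbbk((x))$, a series in $\mathcal O(\mathfrak C)$ is an analytic function of $x'$ on the annulus cut out by $\mathfrak C$. If $\mathfrak C$ contains a ray with $\nu(x)=0$, this annulus is a punctured disc, and the function has at most a pole at its center.

So the $f_{\mathfrak C}$ define a meromorphic function on the rigid analytic projective line. Such a function is rational [FP], that is, it lies in $\Bbbk((x))(x')$. In the same way it lies in $\Bbbk((x'))(x)$.

On a cone inside $\mathfrak C_0$, the fields $\Bbbk((x))$ and $\Bbbk((x'))$ are linearly disjoint over $\Bbbk$. Hence the function lies in $\Bbbk(x,x')$ on that cone, and then on all the others. ∎

**3.5.3.** Let $\tau$ be a triple of coordinates and $\Sigma$ a set of legs. Suppose that in each of the six chambers of $\tau$, the tensors $\mathsf V^F_\Sigma$ of the two adjacent frames are gauge equivalent. Then each entry of the normal form has the same continuation from both sides. By Lemmas 3.6 and 3.7, the normal form is rational and is the same for all frames in $\tau$.

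By Proposition 3.4, the hypothesis holds whenever $\Sigma$ contains at most one element of $\tau$. Take $\Sigma=\{1,3,4\}$, with $\tau=\{2,3,5\}$ and $\tau=\{2,4,5\}$. We find that $\mathsf V^F_{134}$ has the same rational normal form in the frames $(3,5)$, $(2,5)$ and $(4,5)$.

It follows that Lemma 3.5(b), known in the frame $(2,5)$, holds for these three legs in the frame $(4,5)$. It also follows that, over $\mathcal M(\mathfrak C_0)$,
$$
\mathsf V^{(3,5)}_{134}=(G_1'\otimes G_3'\otimes G_4')\,\mathsf V^{(4,5)}_{134}
$$
for some gauge transformation.

Compare this with Proposition 3.4. Uniqueness of gauge equivalences on the legs $\{1,3\}$ gives $G_1'=G_1$. Lemma 3.5(b) then gives
$$
G_{34}=G_3'\otimes G_4' .
$$

Thus the full 5-leg vertices of adjacent frames are gauge equivalent, in every chamber of every triple. The first paragraph now applies to $\Sigma=\{1,\dots,5\}$. The triples connect all twenty frames, so all the $\mathsf V^F$ have the same rational normal form. We call it $\mathsf V$. This proves part 1 of Theorem 1.

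**3.5.4.** Consider an edge in direction 1 and a triple not containing 1. By Proposition 3.4, the matrices of $\mathsf E^F$ in the normal bases agree in every chamber of the triple. By Lemmas 3.6 and 3.7, they are expansions of one rational matrix.

These triples connect all frames not containing 1. We call the common matrix $\mathsf E$, and argue in the same way for the other directions. The pairing $\mathsf E$ is nondegenerate. This proves part 2 of Theorem 1 for edges in $X$.

### 3.6 Connecting edges

**3.6.1.** Let $\mathsf H$ be the pairing of a connecting edge, written in the normal bases. It remains to prove that $\mathsf H=\mathsf E$.

A connecting edge can be placed in the middle of an arbitrarily long chain of edges of the same type in $Z=\mathbb C^2\times Y$. Here $Y$ is a strip geometry. For degrees $(-2)$ it is $A_n\times\mathbb C$, and for degrees $(-1,-1)$ it is the zigzag resolution of $\{xx'=(uu')^n\}$.

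This $Z$ has two admissible subgroups. The first acts on $\mathbb C^2$ and fixes $Y$. The second acts along the chain, so that all edges are connecting and the fixed locus is a union of copies of $\mathbb C^3$.

**Lemma 3.8.** *For both subgroups,*
$$
\mathsf Z^q=\mathsf S^\bullet\Big(\sum_CQ^C\,\hat{\mathsf a}(-\chi(N_C))\Big),\tag{13}
$$
*where $C$ runs over the connected subchains.*

*Proof.* For the first subgroup we may replace the Hilbert scheme by stable pairs [KLTh]. Then (13) is the formula for strip geometries, obtained by gluing copies of [KOO, Theorem 1] as in [KOO, Section 4] and [HS]. In that theorem, the quadratic coefficient divided by the product of the two linear ones is exactly the node factor (3).

For the second subgroup we use [FM]. The authors consider zero-dimensional quotients of a direct sum of structure sheaves of coordinate hyperplanes in a Calabi–Yau $\mathbb C^4$. They prove that the K-theoretic partition function is independent of the framing parameters, and that it factors into rank one partition functions with shifted boxcounting variables.

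Take the weights of $\mathbb C^4$ to be $t_1,t_2,t_3,t_4t_5$. Take one hyperplane for each vertex of the chain, and order the framing parameters along the chain, with ratios proportional to the $Q_e$. Two summands interact through $\chi_{\mathbb C^4}(\mathcal O,\mathcal O')-\chi_{\mathbb C^4}(I,I')$, where $\mathcal O,\mathcal O'$ are the structure sheaves of their hyperplanes. This class is a framing ratio times
$$
c\,(1-\bar{\mathsf I}\,\mathsf I')\qquad\text{or}\qquad M^{-1}(\bar{\mathsf I}\,\mathsf I'-1)\cdot\text{monomial},
$$
according to whether the hyperplanes coincide or not. Correspondingly, $\hat{\mathsf a}(-\chi(N_C))$ equals $-c$ or $\hbar^{1/2}/M$. So each localization term of [FM] is its limit at $Q=0$ times
$$
\mathsf S^\bullet\Big(\sum_CQ^C\,\hat{\mathsf a}(-\chi(N_C))\,(\bar{\mathsf I}_o\mathsf I_{o'}-1)\Big).
$$

The limit is a product of rank one weights. Their boxcounting variables at consecutive vertices satisfy $q'/q=(\kappa\kappa')^{-1}$, and by Section 2.1.1 so do ours. The terms are therefore $\mathsf w(I)\Phi(I)$ divided by the right-hand side of (13). Their sum is independent of $Q$, which proves the lemma. ∎

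**3.6.2.** By what we have proved, the first partition function is the contraction of the vertices $\mathsf V$ by $\mathsf E$. The second is the contraction of the same vertices by $\mathsf H$. By Lemma 3.8, the two contractions agree for all degrees on the chain.

Suppose $\mathsf H=\mathsf E$ in degrees less than $d$, for all connecting edges. Put degree $d$ on the middle edge, and strictly decreasing degrees on either side of it. By Lemma 3.5(a) and the spanning property of caps, the two halves of the chain give vectors that span degree $d$ at the two ends of the middle edge. These vectors are the same in both contractions. Hence $\mathsf H=\mathsf E$ in degree $d$.

This completes the proof of Theorem 1. ∎

## 4. Duality for toric fivefolds

### 4.1

Let $Z$ be any smooth quasiprojective toric Calabi–Yau fivefold. Put $\mathsf V$ at each fixed point and contract along the edges by $\mathsf E$, with degree zero on noncompact legs. The result is a series
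$$
\mathsf Z(Z)\in\mathbb K[[Q_e]] .
$$
By the uniqueness in Theorem 1, it does not depend on the choice of bases or on the labeling of coordinates.

**Theorem 2.** *For every admissible $\mathbb C^\times_q$, the DT partition function $\mathsf Z^q$ is the expansion of $\mathsf Z(Z)$ at $q=0$. In particular, the coefficient of every curve class in $\mathsf Z^q$ is a rational function on a cover of $\mathsf T$, and this function does not depend on the choice of $\mathbb C^\times_q$.*

*Proof.* By Section 2.3.2, $\mathsf Z^q$ is the contraction of the $\mathsf V^F$ by the $\mathsf E^F$. Apply the gauge transformations of Theorem 1 at every fixed point. ∎

### 4.2

We list three instances.

Let $X$ be a smooth quasiprojective toric threefold and $L_4\otimes L_5=K_X$. Apply Theorem 2 to the total space of $L_4\oplus L_5$, with $\mathbb C^\times_q$ and its inverse. The normalized K-theoretic DT series of $X$ is rational in $q$ in each curve class. It is invariant under $q\mapsto q^{-1}$ combined with the exchange of $L_4$ and $L_5$. By [KLTh] the same holds for stable pairs.

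Let $Z$ be a toric fibration over $\mathbb P^1$ with fiber $A_{m-1}\times A_{n-1}$. One admissible subgroup fixes $m$ interacting $A_{n-1}$-fibrations, and another fixes $n$ interacting $A_{m-1}$-fibrations. These are the configurations that engineer DT theories of ranks $m$ and $n$ in [NO]. Theorem 2 identifies their partition functions in all degrees.

Finally, the canonical bundle of $\mathbb P^4$ has no admissible subgroup, since none of its edges can be connecting and each fixed point has only one noncompact leg. The series $\mathsf Z(Z)$ is nevertheless defined, and each of its coefficients is a rational function. Its plethystic logarithm is the natural candidate for the membrane index of this fivefold.

## References

[Ar] N. Arbesfeld, *K-theoretic Donaldson–Thomas theory and the Hilbert scheme of points on a surface*, arXiv:1905.04567.

[BHIR] B. Bastian, S. Hohenegger, A. Iqbal, S.-J. Rey, *Triality in little string theories*, arXiv:1711.07921.

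[BM] M. Bullimore, R. Mouland, *The exact M5-brane superconformal index*, arXiv:2612.04211; *The exact M5-brane index I: instanton formula*, arXiv:2612.04212.

[CO] E. Carlsson, A. Okounkov, *Exts and vertex operators*, arXiv:0801.2565.

[FM] N. Fasola, S. Monavari, *Tetrahedron instantons in Donaldson–Thomas theory*, arXiv:2306.07145.

[FOS] M. Fukuda, Y. Ohkubo, J. Shiraishi, *Generalized Macdonald functions on Fock tensor spaces and duality formula for changing preferred direction*, arXiv:1903.05905.

[FP] J. Fresnel, M. van der Put, *Rigid analytic geometry and its applications*, Birkhäuser, 2004.

[GPS] A. Giacchetto, R. Pandharipande, Y. Schuler, *Membranes and maps*, arXiv:2609.02409.

[HIKLV] B. Haghighat, A. Iqbal, C. Kozçaz, G. Lockhart, C. Vafa, *M-strings*, arXiv:1305.6322.

[HS] D. Holmes, Y. Schuler, *Experiments with membranes, maps and sheaves*, arXiv:2609.03152.

[KLTa] N. Kuhn, O. Leigh, Y. Tanaka, *The blowup formula for the instanton part of Vafa–Witten invariants on projective surfaces*, arXiv:2205.12953.

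[KLTh] N. Kuhn, H. Liu, F. Thimm, *The 3-fold K-theoretic DT/PT vertex correspondence holds*, arXiv:2311.15697.

[KOO] Ya. Kononov, A. Okounkov, A. Osinenko, *The 2-leg vertex in K-theoretic DT theory*, arXiv:1905.01523.

[MNOP] D. Maulik, N. Nekrasov, A. Okounkov, R. Pandharipande, *Gromov–Witten theory and Donaldson–Thomas theory, I*, arXiv:math/0312059.

[NO] N. Nekrasov, A. Okounkov, *Membranes and sheaves*, arXiv:1404.2323.

[NY] H. Nakajima, K. Yoshioka, *Instanton counting on blowup. II. K-theoretic partition function*, arXiv:math/0505553.

[ORV] A. Okounkov, N. Reshetikhin, C. Vafa, *Quantum Calabi–Yau and classical crystals*, arXiv:hep-th/0309208.

[RW] E. Rains, S. O. Warnaar, *A Nekrasov–Okounkov formula for Macdonald polynomials*, arXiv:1606.04613.

[Sc] Y. Schuler, *Gromov–Witten invariants and membrane indices of fivefolds via the topological vertex*, arXiv:2603.24256.

[Sm] A. Smirnov, *Rationality of capped descendent vertex in K-theory*, arXiv:1612.01048.

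[Th] R. W. Thomason, *Une formule de Lefschetz en K-théorie équivariante algébrique*, Duke Math. J. 68 (1992), 447–462.

[Ze] Y. Zenkevich, *Spiralling branes and R-matrices*, arXiv:2312.16990.
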